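# Locally analytic representations of GL₂(F) attached to non-trianguline Lubin–Tate (φ,Γ)-modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be any finite extension of $\mathbf Q_p$. To every non-trianguline $F$-analytic $(\varphi,\Gamma)$-module $D$ of rank two we attach an admissible locally $F$-analytic representation $\Pi(D)$ of $\mathrm{GL}_2(F)$. It determines $D$ and fits in an exact sequence $0\to\Pi(D)^*\otimes\omega\to D\boxtimes\mathbf P^1\to\Pi(D)\to0$. Colmez constructed such representations for $F=\mathbf Q_p$ and for trianguline $D$, and suggested that they exist in general. Our construction is purely local and starts from Dospinescu's formula $u^-=-t^{-1}P_{\rm Sen}(\nabla)$.

## 1. Introduction

Let $F/\mathbf Q_p$ be finite, with integers $\mathcal O$, uniformizer $\pi$ and residue cardinality $q$. Put $\Gamma=\mathcal O^\times$, $G=\mathrm{GL}_2(F)$, $\chi(a)=aq^{-v_\pi(a)}$, and
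$$g=\begin{pmatrix}\pi&0\\0&1\end{pmatrix},\quad w=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad u(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\quad P^+=\begin{pmatrix}\mathcal O\smallsetminus0&\mathcal O\\0&1\end{pmatrix}.$$
The coefficient field must contain a Lubin–Tate period. We fix an algebraically closed, spherically complete extension $K$ of $\mathbf C_p$.

Let $D$ be an $F$-analytic $(\varphi,\Gamma)$-module of rank two over the Robba ring $R$ of $K$. We assume that its determinant is given by a character $\delta$ of $F^\times$; this is automatic if $D$ is defined over a finite extension of $F$ [FX]. Put $\omega=\delta\chi^{-1}$, and let $P(X)=(X-k_1)(X-k_2)$ be the Sen polynomial. Call $D$ *non-trianguline* if it contains no common eigenvector of $\varphi$ and $\Gamma$. The module $D$ defines a $P^+$-equivariant sheaf $U\mapsto D\boxtimes U$ on $\mathcal O$.

### Previous results

* For $F=\mathbf Q_p$, Colmez extends this sheaf to a $G$-equivariant sheaf on $\mathbf P^1$ and obtains $\Pi(D)$ as a quotient of $D\boxtimes\mathbf P^1$ ([C1, C2]; see also [CDP]). The non-trianguline case is deduced from the crystalline case by Zariski density.
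* For general $F$, Colmez [C2] treats trianguline $D$ by assembling principal series. He suggests that the whole correspondence should extend to $\mathrm{GL}_2(F)$. Gaisin and Rodrigues Jacinto [GR] treat regular trianguline families for $\mathbf Q_p$.
* For $F\ne\mathbf Q_p$, patching [CEG] gives candidates which are not known in general to be local; see [BHH] for the locality problem modulo $p$. In de Rham cases there are geometric descriptions using the Drinfeld tower [QS].

To my knowledge, neither the sheaf nor $\Pi(D)$ had been constructed from a non-trianguline $D$ when $F\neq\mathbf Q_p$.

### New results

**Theorem A.** *For every $D$ as above, the sheaf extends to a $G$-equivariant sheaf on $\mathbf P^1(F)$ with central character $\omega$. The space $V=D\boxtimes\mathbf P^1$ is a union of Fréchet modules over the $F$-analytic distribution algebra of $\mathrm{GL}_2(\mathcal O)$. It carries a perfect pairing satisfying $\langle hv,hv'\rangle=\omega(\det h)\langle v,v'\rangle$ for $h\in G$.*

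**Theorem B.** *Suppose $D$ is non-trianguline. Let $E\subset V$ be the span of the eigenvectors of $g$. Put $M=E^\perp$ and $\Pi(D)=V/M$.*

1. *$M$ is $G$-stable and $M=M^\perp$. There is an exact sequence of topological $G$-modules*
$$0\to\Pi(D)^*\otimes(\omega\circ\det)\to D\boxtimes\mathbf P^1\to\Pi(D)\to0.$$
2. *$\Pi(D)$ is a strongly admissible locally $F$-analytic representation in the sense of [ST2]. Its central character is $\omega$, and the Casimir element acts by $((k_1-k_2)^2-1)/2$.*
3. *Let $H=\exp(\mathcal OX)$ be a small open subgroup of the unramified norm-one torus. Then $\Pi(D)|_H\cong C^{\rm la}(H,K)^{2n_H}$, where $n_H=\#(H\backslash\mathbf P^1(F))$.*
4. *If $D'$ is also non-trianguline, then $\Pi(D)\cong\Pi(D')$ if and only if $D\cong D'$.*

Let $L/F$ be finite. Berger [Be] proved that $F$-analytic $L$-representations $W$ of $\mathrm{Gal}(\overline F/F)$ are equivalent to étale $F$-analytic $(\varphi,\Gamma)$-modules $D(W)$ over the Robba ring of $L$.

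**Corollary C.** *Let $W$ be $F$-analytic of dimension two, with $D(W)$ non-trianguline over every finite extension of $L$. Then Theorem B applies to $D(W)_K$, and the resulting representation of $\mathrm{GL}_2(F)$ determines $W$.*

There is no condition on $p$, on $F$, or on $k_1,k_2$. We do not address irreducibility, unitary completions, local–global compatibility, or descent of the coefficients.

### Method and credit

Dospinescu [Do] deduced $u^-=-t^{-1}P(\nabla)$ from Colmez's group action. The formula makes sense without a group action, as used for instance in [C3, Wu]. We apply it twice. First we exponentiate it on a single annulus and propagate the result by Frobenius (§3). Then we use the Casimir identity $u^-u^+=-P(\nabla+1)$ to show that the obstruction to Colmez's functional equation satisfies a difference equation on $\mathbf G_m$ with no nonzero solution (§7). This produces enough eigenvectors of $g$ to define $M$ (§8).

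The sheaf formalism, the pairing and the modules $\mathcal C_\alpha$ come from [C1, C2]. For $\mathbf Q_p$, Nakamura [Na] uses the alternating form of §7 to deduce local $\varepsilon$-isomorphisms from Colmez's theorem; we argue in the opposite direction. Section 4 adapts Tate's theory of residues [Ta]. Sections 5 and 6 adapt perturbation arguments of [SV] and [KPX]. Coadmissibility of $D^{\psi=1}$ was recently proved in [SS]; we prove directly the version with a parameter that we need.

## 2. Setting

Let $R^+\subset R$ be the ring of analytic functions on the open unit disc, with variable $T$. Give the disc the Lubin–Tate structure with $[\pi](T)=\pi T+T^q$. Put $\sigma_af=f\circ[a]$ and $\varphi=\sigma_\pi$.

Write $\mathcal D(\cdot)$ for locally $F$-analytic distributions. By [ST1], $R^+=\mathcal D(\mathcal O)$. Let $\eta(b)$ be the Dirac mass at $b$, and let $t$ be the derivative at $0$. Then $t$ is a nonzero multiple of the Lubin–Tate logarithm. Its zeros are the torsion points, and $dt$ vanishes nowhere. We have
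$$\sigma_a\eta(b)=\eta(ab),\qquad\sigma_at=at,\qquad R=\bigoplus_{i\in\mathcal O/\pi}\eta(i)\varphi(R).$$

The module $D$ is free over $R$, with commuting continuous semilinear actions of $\varphi$ and $\Gamma$, and $\varphi^*D\cong D$. Fix a basis. Choose $\rho_0\in p^{\mathbf Q}$ close enough to $1$ that these structures are defined on $|T|\ge\rho_0$. Put $\rho_m=\rho_0^{1/q^m}$, and arrange that no circle $|T|=\rho_m$ contains a torsion point. We use three spaces of sections:

* the Fréchet space $D^m$, on $\rho_m\le|T|<1$;
* the Banach space $D_{[m]}$, on $\rho_m\le|T|\le\rho_{m+1}$;
* the Banach space $D_m$, on $|T|=\rho_m$, with Gauss norm $\|\cdot\|_m$.

The condition of $F$-analyticity means that on each of these Banach spaces $\sigma_a=\exp(\log(a)\nabla)$ for $a$ near $1$, where $\nabla$ is a bounded operator.

The monoid $P^+$ acts by $\left(\begin{smallmatrix}a&b\\0&1\end{smallmatrix}\right)x=\eta(b)\sigma_ax$. With $h_i=u(i)g$ we have
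$$D^{m+1}=\bigoplus_{i\in\mathcal O/\pi}h_iD^m,\tag{1}$$
and likewise for $D_{[m]}$ and $D_m$. Define $\psi(\sum h_ix_i)=x_0$.

The sheaf on $\mathcal O$ is given by $D\boxtimes h\mathcal O=hD$ for $h\in P^+$. We extend sections by zero and write $\mathrm{Res}_U$ for the restriction projectors. Put $Y=D\boxtimes\mathcal O^\times=\ker\psi$, so that $\mathrm{Res}_{\mathcal O^\times}=1-\varphi\psi$.

Identify $\wedge^2D$ with $R$ using a $\delta$-eigenvector, and put
$$\langle x,y\rangle=\mathrm{res}\big((\sigma_{-1}x\wedge y)\,dt\big).$$
This identifies $D$ with its continuous dual, and it can be computed on any circle where $x$ and $y$ converge.

We have $\mathrm{res}(\sigma_a(f)dt)=\chi(a)^{-1}\mathrm{res}(f\,dt)$. Translation by $\pi$-torsion points shows that $\mathrm{res}(\eta(i)\varphi(f)dt)=0$ for $i\in\mathcal O^\times$. Hence sections with disjoint supports are orthogonal, and
$$\langle hx,hy\rangle=\omega(\det h)\langle x,y\rangle\quad(h\in P^+),\qquad\langle y,x\rangle=-\omega(-1)\langle x,y\rangle.\tag{2}$$

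## 3. Proof of Theorem A

**The Lie algebra.** On $R$ we have $\nabla=t\,d/dt$. So $\nabla$ acts on the fibre of $D$ at each torsion point in $|T|\ge\rho_0$. The operators $\sigma_a$ and $\varphi$ identify all these fibres, and $P$ is by definition the common characteristic polynomial. As in [Do], Cayley–Hamilton shows that $P(\nabla)$ has image divisible by $t$.

Put $\kappa=\omega'(1)=k_1+k_2-1$, and let $\mathfrak g=\mathfrak{gl}_2(F)$ act by
$$E_{11}=\nabla,\qquad E_{22}=\kappa-\nabla,\qquad u^+=t,\qquad u^-=-t^{-1}P(\nabla).$$
These operators are bounded on every $D_{[m]}$ and $D_m$. From $\nabla t=t(\nabla+1)$ we get
$$u^+u^-=-P(\nabla),\qquad u^-u^+=-P(\nabla+1).\tag{3}$$
The relations of $\mathfrak g$ follow, as does the value of the Casimir element.

We also have
$$h\circ X=\mathrm{Ad}(h)(X)\circ h\qquad(h\in P^+,\ X\in\mathfrak g).\tag{4}$$
This is clear for $h=\sigma_a$. For $h=u(b)$ it follows from $\eta(b)\nabla\eta(-b)=\nabla-bt$ and
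$$-t^{-1}P(\nabla-bt)=u^-+b(2\nabla-\kappa)-b^2t.$$

By (2), the transposes of $t$ and $\nabla$ are $-t$ and $\kappa-\nabla$. On $D_0$, where $t$ is invertible, the transpose of $u^-$ is therefore
$$P(\kappa-\nabla)t^{-1}=P(\nabla+1)t^{-1}=-u^-.$$

**Integration on one annulus.** Let $G_n=1+\pi^nM_2(\mathcal O)$ and $P_0=P^+\cap\mathrm{GL}_2(\mathcal O)$. Let scalars act by $\omega$. For $N$ large, the exponential series and the Campbell–Hausdorff formula give an action of $G_{N-1}$ on the three Banach spaces $D_{[0]}$, $D_0$, $D_1$. We take $N$ so large that upper triangular elements of $G_{N-1}$ act as already prescribed.

By (4), these actions combine into an action of $J=F^\times P_0G_N$. This is the group generated by the scalars and by the matrices in $\mathrm{GL}_2(\mathcal O)$ with lower left entry in $\pi^N\mathcal O$.

For $k\in J$ and $i\in\mathcal O$, we can write $kh_i=h_jk'$ with $k'\in J$. We claim that
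$$k(h_ix)=h_j(k'x)\quad\text{in }D_1,\qquad x\in D_0.\tag{5}$$
It suffices to check this on generators of $J$. It is clear for $k\in F^\times P_0$. If $k=\exp X\in G_N$, take $j=i$ and $k'=\exp(\mathrm{Ad}(h_i^{-1})X)\in G_{N-1}$. Then (5) follows from (4), term by term.

**Propagation.** Using (1), take formula (5) as the inductive definition of an action of $J$ on every $D_{[m]}$ and $D_m$, starting from $m=0$. The claim says that on $D_1$ this recovers the exponential action. So both restriction maps $D_{[0]}\to D_0$ and $D_{[0]}\to D_1$ are equivariant. By induction, so are $D_{[m]}\to D_m$ and $D_{[m]}\to D_{m+1}$.

The actions therefore glue to a continuous action on each $D^m$, hence on $D$. The same induction shows that $G_{N+m}$ acts on $D_{[m]}$ by exponentials, and that $J$ multiplies the pairing by $\omega\circ\det$.

**Gluing.** By (5), the actions of $P^+$ and $J$ combine into an action of the monoid
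$$\Sigma=P^+J=F^\times\left\{\begin{pmatrix}a&b\\c&1\end{pmatrix}\in G:\ a,b\in\mathcal O,\ c\in\pi^N\mathcal O\right\}.$$
Each $s\in\Sigma$ maps $D$ isomorphically onto $D\boxtimes s\mathcal O$.

Suppose $h\in G$ and $b,hb\in\mathcal O$. For $n$ large, $s=u(b)g^n$ satisfies $hs\in\Sigma$. Define $h$ on $D\boxtimes s\mathcal O$ as $(hs)\circ s^{-1}$. Since $\Sigma$ acts, these maps are independent of choices, compatible with shrinking the ball, and compatible with composition.

Place a copy of the sheaf on each chart $h\mathcal O$, for $h\in G$, and glue by these maps. This gives a $G$-equivariant sheaf on $\mathbf P^1$, with $V=D\oplus wgD$. The pairings glue as well.

Define $V^m$, $V_{[m]}$, $V_m$ using the two pieces $\mathcal O$ and $w(\pi\mathcal O)$. For $h\in\mathrm{GL}_2(\mathcal O)$ and $b\in\mathcal O$, we have $hu(b)g^N\in\Sigma\cup w\Sigma$. So $\mathrm{GL}_2(\mathcal O)$ acts on these spaces for $m\ge N$. On the Banach spaces the action is locally $F$-analytic, since an open subgroup acts by exponentials. Hence distributions act continuously on $V^m$. ∎

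## 4. Operators on Robba spaces

A *Robba space* is a topological vector space $\mathcal T$ isomorphic to $R^d$. Examples are $D$, $Y$ and $V$. Its *steps* are the Fréchet subspaces of series converging on a fixed annulus $r\le|T|<1$.

Let $A$ be $K$, or the ring of functions on a closed annulus or circle in a new variable $\alpha$. Let $\mathcal T_A$ be the union of the spaces $A\widehat\otimes(\text{step})$. An *operator* is a continuous $A$-linear map $\mathcal T_A\to\mathcal T'_A$. It maps each step into a step.

Write $u(T^j)=\sum_iu_{ij}T^i$, with matrix coefficients $u_{ij}$. Continuity means that $|u_{ij}|r^is^{-j}$ is bounded on each quadrant, for radii $r,s\in(0,1)$ quantified as follows.

| quadrant | radii |
|---|---|
| $i,j\ge0$ | for all $r$, for some $s$ |
| $i,j<0$ | for all $s$, for some $r$ |
| $i\ge0>j$ | for all $r,s$ |
| $i<0\le j$ | for some $r,s$ |

These conditions are preserved by transposition $u\mapsto u^*$.

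Call $u$ *positive* if its image lies in one step, and *negative* if $u^*$ is positive. Both classes are two-sided ideals and do not depend on coordinates. Both are preserved by specializing $\alpha$ and by taking the constant term in $\alpha$, written $\mathrm{CT}$.

By the closed graph theorem, $u$ is positive exactly when $r$ in the second row can be chosen independently of $s$. Likewise $u$ is negative exactly when $s$ in the first row can be chosen independently of $r$. So an operator that is both is given by a kernel
$$k(T,T')=\sum u_{ij}T^iT'^{-j-1},\qquad (ux)(T)=\mathrm{res}_{T'}\big(k(T,T')x(T')\,dT'\big),$$
which converges on some $r\le|T|,|T'|<1$. We call it a *kernel operator*.

A *polarization* is a positive operator $\Theta$ such that $1-\Theta$ is negative. Write $e_{\ge N}$ and $e_{<N}$ for the truncations of Laurent series. Then $e_{\ge0}$ is a polarization, and any two polarizations differ by a kernel operator. In the next two lemmas $A=K$.

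**Lemma 4.1.** *If $k$ is a kernel operator on $\mathcal T$, then $1-k$ is the sum of an invertible operator and one of finite rank.*

*Proof.* For $r$ near $1$, the operator $k$ maps both $\mathcal T$ and the Banach space on $|T|=r$ continuously into the step $|T|\ge r$. If its norm on that Banach space is less than $1$, then $1+k+k(1-k)^{-1}k$ inverts $1-k$ on $\mathcal T$. In general, deleting finitely many matrix entries makes the norm less than $1$. ∎

**Lemma 4.2.** *Let $\mathcal L\subset R^d$ be an $R^+$-submodule. Suppose there are polarizations $\Theta,\Theta'$ with $\operatorname{im}\Theta\subset\mathcal L$ and $\Theta'|_{\mathcal L}=1$. Then $\mathcal L=\Phi(R^+)^d$ for some $\Phi\in\mathrm{GL}_d(R)$. If $\Theta$ is a projector onto $\mathcal L$, and $k(T,T')$ represents $\Theta-e_{\ge0}$, then*
$$\operatorname{tr}k(T,T)\,dT\equiv-d\log\det\Phi\pmod{R^+dT}.$$

*Proof.* Put $k=\Theta-e_{\ge0}$. For large $N$, the operator $1+e_{\ge N}ke_{\ge N}$ is invertible by the previous proof. Hence $\mathcal L$ contains the columns of a matrix
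$$\Phi_0=T^N\cdot1+(\text{terms of lower degree}).$$
The function $T^{-Nd}\det\Phi_0$ is nonzero and analytic on a closed disc about $\infty$. It has finitely many zeros there, so $\Phi_0\in\mathrm{GL}_d(R)$.

After changing basis we may assume $\mathcal L\supset(R^+)^d$. The kernel operator $\Theta'-e_{\ge0}$ is the identity on $\mathcal L\cap\ker e_{\ge0}$. By Lemma 4.1, $\mathcal L/(R^+)^d$ is finite-dimensional. It is killed by a nonzero polynomial, which is a unit of $R$. Elementary divisors over $K[T]$ give the first assertion.

For the second, $\Phi^{-1}\Theta\Phi-e_{\ge0}$ kills $(R^+)^d$ and has image in $(R^+)^d$. So it is represented by a power series in $T,T'$, and contributes an element of $R^+$ to the trace. The remaining operator $\Phi e_{\ge0}\Phi^{-1}-e_{\ge0}$ is represented by
$$\frac{\Phi(T)\Phi(T')^{-1}-1}{T'-T},$$
whose value on the diagonal is $-(d\Phi/dT)\Phi^{-1}$. ∎

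## 5. Restriction to tori

Consider either $\Gamma$ acting on $\mathcal O^\times$, or the unramified norm-one torus in $\mathrm{GL}_2(\mathcal O)$ acting on $\mathbf P^1$. Choose a generator $X$ of its Lie algebra whose vector field has value $1$ at the point $1$. Put $H_m=\exp(\pi^m\mathcal OX)$, and let $H=H_n$ with $n$ large.

Identify $\mathcal D(H)$ with $R^+$. Call its variable $Z$, and let $R(H)$ be the corresponding Robba ring. The $H$-orbit of $1$ is $1+\pi^n\mathcal O$. The centralizer of $H$ in $\mathrm{GL}_2(\mathcal O)$ permutes the orbits transitively.

**Lemma 5.1.** *For each orbit $U$, the action of $\mathcal D(H)$ on $D\boxtimes U$ extends to $R(H)$, and $D\boxtimes U\cong R(H)^2$ topologically. For large $m$, the space $(D\boxtimes U)_m$ is the corresponding module on $|Z|=\rho_{m-n}$.*

*Proof.* We may take $U=1+\pi^n\mathcal O$. Put $s_m=u(1)g^m$. A matrix calculation gives
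$$s_m^{-1}\exp(b\pi^mX)s_m=u(b)c_m(b),\qquad c_m\to1\text{ in }M_2(F\langle b\rangle).$$
So $H_m\cong\mathcal O$ acts on $s_mD_{[0]}\cong D_{[0]}$ by $\eta(b)c_m(b)$, where $c_m\to1$ in $\mathrm{End}(D_{[0]})\langle b\rangle$. Integrate against the distribution $T$. It follows that the variable of $\mathcal D(H_m)$ acts by an operator $Z_m$ tending to $T$ in operator norm.

For large $m$ we have $\epsilon=\|Z_m-T\|/\rho_0<1$. Then $Z_m$ is invertible, and $\|Z_m^j-T^j\|\le\epsilon\|T^j\|$ for all $j\in\mathbf Z$. If $x_1,x_2$ is our basis of $D$, the map
$$(f_1,f_2)\mapsto f_1(Z_m)x_1+f_2(Z_m)x_2$$
is within $\epsilon$ of a bijective isometry, so it is bijective. Thus $s_mD_{[0]}$ is free of rank two on the annulus $\rho_0\le|Z_m|\le\rho_1$. The same argument applies on both boundary circles, with the same basis.

Now $(D\boxtimes U)_{[m]}=\mathcal D(H)\otimes_{\mathcal D(H_m)}s_mD_{[0]}$, and the inclusion $\mathcal D(H_m)\subset\mathcal D(H)$ is $\varphi^{m-n}$. So this space is free of rank two on $\rho_{m-n}\le|Z|\le\rho_{m-n+1}$.

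These structures agree on common circles, because Laurent polynomials in $Z$ are dense. They glue to a vector bundle on a half-open annulus, whose space of sections is $(D\boxtimes U)^m$. Over a spherically complete field, such a bundle is free [Ke, §3]. ∎

We will extend identities from $H$ to $R(H)$ without further comment. This is legitimate because $K[H]$ is dense in $\mathcal D(H)$, and $\mathcal D(H)[1/Z]$ is dense in $R(H)$.

## 6. The operator $\psi-\alpha$

From now on $D$ is non-trianguline. Twisting $D$ by an unramified character $\mu$ twists $V$ by $\mu\circ\det$. So in §§6–8 we may assume $\omega(\pi)=1$. Then $\psi^*=\varphi$, the element $g$ preserves the pairing, and $wgw=g^{-1}$ on $V$.

For integers $N'\le N$, put
$$\varepsilon=\alpha\varphi e_{\ge N}+\alpha^{-1}\psi e_{<N'}.$$
Then
$$(\psi-\alpha)(\varphi e_{\ge N}-\alpha^{-1}e_{<N'})=e_{\ge N}+e_{<N'}-\varepsilon.\tag{6}$$
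Fix $m\ge1$. Comparing Gauss norms on adjacent circles gives a constant $c_m$ with
$$\|\varphi e_{\ge N}\|_m\le c_m\rho_m^{(q-1)N},\qquad\|\psi e_{<N'}\|_m\le c_m\rho_m^{-(1-1/q)N'}.\tag{7}$$

If $\|\varepsilon\|_m<1$, then $\sum\varepsilon^j$ converges to an operator on all of $D_A$. Indeed, for $l\ge1$ the operator $\varepsilon$ maps $D_A^{l+1}$ into $D_A^l$, and $\|\varepsilon x\|_{l+1}\le c'_l\|x\|_l$. So any element enters $D_A^m$ after finitely many iterations, and geometric decay on the circle $m$ propagates to every larger circle. The same holds for $\alpha\varphi e_{\ge N}$ in place of $\varepsilon$.

**Proposition 6.1.** *Over any closed annulus in $\alpha$, the operator $\psi-\alpha$ has a right inverse $s_\alpha$, and $1-\alpha\varphi$ has a left inverse $\lambda_\alpha$.*

*Proof.* Take $N'=-N$ with $N$ large, and put $e=1-e_{\ge N}-e_{<-N}$. By (6) and (7), there is an operator $s'$ with
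$$(\psi-\alpha)s'=1-e(1-\varepsilon)^{-1}.$$
Since $e$ has finite rank, the cokernel of $\psi-\alpha$ is a finite $A$-module.

The same identity shows that every linear form on the fibre $D/(\psi-\alpha_0)D$ is continuous on $D$. So the dual of this fibre is $D^{\varphi=\alpha_0}$, which is therefore finite-dimensional. If nonzero, it would contain an eigenvector of $\Gamma$. Hence all fibres vanish, and the cokernel is zero.

Choose a right inverse $s''$ of $\psi-\alpha$ on the finite free module $\operatorname{im}e$. Put $s_\alpha=s'+s''e(1-\varepsilon)^{-1}$. Transposing and replacing $\alpha$ by $\alpha^{-1}$ gives $\lambda_\alpha$, up to a unit. ∎

Since $\psi D^{m+1}\subset D^m$, we have
$$x\in D_A,\quad(\psi-\alpha)x\in D_A^0\quad\Longrightarrow\quad x\in D_A^0.\tag{8}$$
For $\alpha\in K^\times$ put
$$\mathcal C_\alpha=(1-\alpha\varphi)D^{\psi=\alpha}=Y\cap(1-\alpha\varphi)D.$$

**Lemma 6.2.** *The orthogonal of $\mathcal C_\alpha$ in $Y$ is $\mathcal C_{1/\alpha}$. Over any closed annulus there is a polarization $Q$ of $Y_A$ whose value at each $\alpha$ is a projector onto $\mathcal C_\alpha$.*

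*Proof.* Since $Y\perp\varphi D$, an element $y\in Y$ is orthogonal to $\mathcal C_\alpha$ exactly when it is orthogonal to
$$\ker(\psi-\alpha)=\operatorname{im}\big(1-s_\alpha(\psi-\alpha)\big).$$
This means $y=(\varphi-\alpha)s_\alpha^*y$, which is equivalent to $y\in\mathcal C_{1/\alpha}$.

Put $Q=(1-\alpha\varphi)(1-s_\alpha(\psi-\alpha))\lambda_\alpha|_Y$. Its values are projectors onto $\mathcal C_\alpha$. Suppose $y\in Y_A$ has $y(\alpha)\in\mathcal C_\alpha$ for all $\alpha$. Applying (8) to $\lambda_\alpha y$ gives $y\in D_A^1$. So $Q$ is positive. The values of $1-Q^*$ lie in $\mathcal C_{1/\alpha}$, so it is positive for the same reason. ∎

## 7. The functional equation

**Theorem 7.1.** *For every $\alpha\in K^\times$ we have $w\mathcal C_\alpha=\mathcal C_{1/\alpha}$.*

*Proof.* Put $\Lambda=\mathcal D(\Gamma)$ and $\mathcal R=\Lambda\otimes_{\mathcal D(H)}R(H)$, with $H\subset\Gamma$ as in §5. By Lemma 5.1, $Y$ is topologically free of rank two over $\mathcal R$.

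The inclusion $\Lambda\subset\mathcal R$ is a finite product of copies of $R^+\subset R$. Indeed, $\Gamma$ is the product of a finite group and a group isomorphic to an open subgroup of $\mathcal O$. The character variety of the latter is the quotient of the Lubin–Tate disc by a finite subgroup. This quotient is a disc, with coordinate the norm of $T$, and it is finite over the character disc of $H$.

The element $\nabla\in\Lambda$ sends a character to its derivative at $1$, and $d\nabla$ vanishes nowhere. Write $\mathrm{res}$ for the sum of the residues over the discs. The pairing $\mathrm{res}(ff'\,d\nabla)$ on $\mathcal R$ is perfect, and $\Lambda$ is its own orthogonal.

Let $\tau$ be the automorphism with $\tau(\sigma_a)=a\sigma_a$. It is a translation of the character variety, so it acts on $\mathcal R$ and preserves residues. We have $\tau(\nabla)=\nabla+1$, and $f\circ t=t\circ\tau(f)$ on $Y$.

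**Step 1: an alternating form.** On $Y$ put $b(x,y)=\langle wx,y\rangle$. By invariance and (2), the form $b$ is perfect and alternating, and $b(\sigma_ax,y)=b(x,\sigma_ay)$. So there is a perfect alternating $\mathcal R$-bilinear form $B:Y\times Y\to\mathcal R$ with
$$b(fx,y)=\mathrm{res}\big(fB(x,y)\,d\nabla\big).$$
Use $wu^+=u^-w$, the skew-adjointness of $u^-$, and (3). They give
$$b(f\cdot tx,ty)=-\langle w\tau(f)x,u^-u^+y\rangle=b\big(\tau(f)x,P(\nabla+1)y\big).$$
Therefore
$$B(tx,ty)=P(\nabla)\,\tau^{-1}\big(B(x,y)\big).\tag{9}$$

Replace $Q$ by $\sum_i\epsilon_iQ\epsilon_i$, where the $\epsilon_i\in\Lambda$ are the idempotents of the discs. This retains the properties in Lemma 6.2. By Lemma 4.2, $\mathcal C_\alpha$ has a $\Lambda$-basis $y_1,y_2$ which is an $\mathcal R$-basis of $Y$. Put
$$f_\alpha=B(y_1,y_2)\in\mathcal R^\times,\qquad\theta_\alpha(a)=\mathrm{res}(\sigma_a\,d\log f_\alpha)\quad(a\in\Gamma).$$
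The number $\theta_\alpha(a)$ does not depend on the basis. We will show that $f_\alpha\in\Lambda^\times$.

**Step 2: $\theta_\alpha(a)$ is analytic in $\alpha\in\mathbf G_m$.** Take a basis of $\mathcal C_1$ as coordinates on $Y$. If $\mathcal C_\alpha=\Phi_\alpha\Lambda^2$, then $f_\alpha=f_1\det\Phi_\alpha$. Over a closed annulus, $Q-e_{\ge0}$ is represented on each disc by a kernel $k_\alpha$ with coefficients in $A$. Writing $Z$ for the coordinate on each disc, Lemma 4.2 gives
$$\theta_\alpha(a)=\theta_1(a)-\mathrm{res}\big(\sigma_a\operatorname{tr}k_\alpha(Z,Z)\,dZ\big)\in A.$$
In particular, the integer $\theta_\alpha(1)$ is independent of $\alpha$.

**Step 3: the determinant of $t$.** Put $\beta=\alpha/\pi$. We have $t\mathcal C_\alpha\subset\mathcal C_\beta$. Let $d_\alpha\in\Lambda$ be the determinant of $ty_1,ty_2$ in the chosen basis of $\mathcal C_\beta$. By (9),
$$d_\alpha f_\beta=P(\nabla)\,\tau^{-1}(f_\alpha).\tag{10}$$
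We claim that $P(\nabla)$ divides $d_\alpha$ in $\Lambda$.

Let $S_n$ be the sum of the fibres of $D$ at the points of exact order $\pi^n$. Interpolation on the annulus gives $D^0/tD^0=\prod_{n\ge n_0}S_n$. The maps $\varphi:S_n\to S_{n+1}$ and $\psi:S_{n+1}\to S_n$ satisfy $\psi\varphi=1$. So any element of $S_n$ extends to a sequence $(x_j)$ with $\psi x_{j+1}=\beta x_j$.

Lift this sequence to $x\in D^0$, and write $(\psi-\beta)x=ty/\pi$ with $y\in D^0$. By Proposition 6.1 and (8), we have $y=(\psi-\alpha)x'$ with $x'\in D^0$. Then $x-tx'$ lies in $D^{\psi=\beta}$ and has the prescribed image in $S_n$. Thus
$$\mathcal C_\beta/t\mathcal C_\alpha\cong D^{\psi=\beta}/tD^{\psi=\alpha}$$
surjects $\Lambda$-linearly onto each $S_n$.

As a representation of $\Gamma$, the space $S_n$ is induced from the action of $1+\pi^n\mathcal O$ on one fibre. Frobenius identifies this fibre with a fixed fibre of order $\pi^{n_0}$. So for large $n$ the action on it is $\exp(\log(a)\nabla)$.

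Fix an $F$-analytic character $\xi$ of $\Gamma$. For large $n$, the generalized $\xi$-eigenspace of $S_n$ then has dimension equal to the multiplicity of $\xi'(1)$ as a root of $P$. This multiplicity is $\mathrm{ord}_\xi P(\nabla)$. Hence $\mathrm{ord}_\xi d_\alpha\ge\mathrm{ord}_\xi P(\nabla)$, which proves the claim.

By (10), the number of zeros of $d_\alpha/P(\nabla)$ is $\theta_\alpha(1)-\theta_\beta(1)=0$. So $d_\alpha/P(\nabla)\in\Lambda^\times$.

**Step 4: the difference equation.** Taking logarithmic derivatives in (10) now gives
$$\theta_{\alpha/\pi}(a)=a\,\theta_\alpha(a).$$
Write $\theta_\alpha(a)=\sum_{j\in\mathbf Z}c_j\alpha^j$. Then $(\pi^{-j}-a)c_j=0$ for all $j$. So $\theta_\alpha(a)=0$ for $a\ne1$, and for $a=1$ by continuity.

Since the $\sigma_a$ span a dense subspace of $\Lambda$, we get $d\log f_\alpha\in\Lambda\,d\nabla$. On each disc, a unit of the Robba ring factors as $Z^jf^+f^-$, where $f^+\in(R^+)^\times$ and $f^-$ is a unit on a disc about $\infty$ with $f^-(\infty)=1$ [Mo]. The absence of negative powers in $d\log f_\alpha$ forces $j=0$ and $f^-=1$. So $f_\alpha\in\Lambda^\times$.

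It follows that $B(\mathcal C_\alpha,\mathcal C_\alpha)\subset\Lambda$, so $b(\mathcal C_\alpha,\mathcal C_\alpha)=0$. By Lemma 6.2, $w\mathcal C_\alpha\subset\mathcal C_{1/\alpha}$. Equality follows from $w^2=1$. ∎

## 8. The invariant Lagrangian

Put $E_\alpha=\{z\in V:g^{-1}z=\alpha z\}$, so that $wE_\alpha=E_{1/\alpha}$. Recall that $\mathrm{Res}_{\mathcal O}g^{-1}=\psi\,\mathrm{Res}_{\mathcal O}$.

**Lemma 8.1.** *Restriction to $\mathcal O^\times$ is a bijection $E_\alpha\to\mathcal C_\alpha$, with inverse*
$$z_\alpha(y)=\lambda_\alpha y+w\lambda_{1/\alpha}wy-y.$$

*Proof.* Let $z\in E_\alpha$. Then $x=\mathrm{Res}_{\mathcal O}z\in D^{\psi=\alpha}$ and $x'=\mathrm{Res}_{\mathcal O}wz\in D^{\psi=1/\alpha}$. The restriction $y$ of $z$ to $\mathcal O^\times$ satisfies $y=(1-\alpha\varphi)x$ and $wy=(1-\alpha^{-1}\varphi)x'$. Hence $z=z_\alpha(y)$.

Conversely, given $y\in\mathcal C_\alpha$, Theorem 7.1 supplies such $x$ and $x'$, and they glue to $z=z_\alpha(y)$. Their eigenvalue equations say that $(g^{-1}-\alpha)z$ vanishes on $\mathcal O$ and on $g^{-1}w\mathcal O=\mathbf P^1\smallsetminus\mathcal O$. ∎

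So $\mathbf z=z_\alpha Q:Y_A\to V_A$ is an operator whose value at each $\alpha$ has image $E_\alpha$. It is positive by (8). The space $M=E^\perp$ is closed, and it is stable under $w$ and the diagonal matrices.

**Lemma 8.2.** *For all $b\in F$ we have $u(b)E\subset M$.*

*Proof.* Let $z\in E_\alpha$ and $z'\in E_\beta$. The function $f(b)=\langle u(b)z,z'\rangle$ is analytic near $0$ and satisfies $f(\pi b)=\alpha\beta f(b)$. If $\alpha\beta\notin\pi^{\mathbf Z}$, it vanishes near $0$, and hence everywhere. In general, move $z$ in the analytic family $\mathbf z$ and use continuity in $\alpha$. ∎

**Lemma 8.3.** *There is a polarization $\Theta$ of $V$ with image in $M$.*

*Proof.* Put $\zeta=\mathrm{CT}(\mathbf z):Y\to V$. It is positive. By Lemma 8.2, $h\zeta(Y)\subset M$ whenever $h=u(b)$ or $h=wu(b)$.

We claim that $\zeta$ differs from the inclusion by a negative operator. The transpose $\mathbf z^*$ satisfies $\mathbf z^*g=\alpha\mathbf z^*$ and $\mathbf z^*|_Y=Q^*$. For $k$ large, any $v\in V$ can be written
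$$v=g^kx+g^{-k}wx'+\sum_{|j|<k}g^jy_j,\qquad x,x'\in D^0,\quad y_j\in Y,$$
with $y_0=\mathrm{Res}_{\mathcal O^\times}v$. Since $Q^*-1$ is positive, we get $\mathbf z^*v\equiv\sum\alpha^jy_j$ modulo a step of $Y_A$ that is independent of $v$. Taking constant terms shows that $\zeta^*-\mathrm{Res}_{\mathcal O^\times}$ is positive. This proves the claim.

Partition $\mathbf P^1$ into finitely many compact opens $U_j\subset\gamma_j\mathcal O^\times$, with each $\gamma_j$ of the form $u(b)$ or $wu(b)$. Then $\Theta=\sum_j\gamma_j\zeta\gamma_j^{-1}\mathrm{Res}_{U_j}$ has the required properties. ∎

Call $x\in D$ *tempered* if, for some $c\in K^\times$, the sequence $(c^k\psi^kx)_{k\ge0}$ is bounded in some $D^m$. Let $V_{\rm t}$ be the space of $v\in V$ such that $\mathrm{Res}_{\mathcal O}v$ and $\mathrm{Res}_{\mathcal O}wv$ are tempered. It is stable under $w$ and $g^{\pm1}$, and it contains the tempered elements of $D$.

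**Lemma 8.4.** *A continuous linear form on $V$ which vanishes on $M\cap V_{\rm t}$ vanishes on $M$.*

*Proof.* We first construct tempered elements. Fix $m\ge1$ and take $N'=N$ in (6). The product of the two bounds in (7) tends to $0$ as $N\to\infty$. So we can choose circles $|\alpha|=C_N$ on which both terms of $\varepsilon$ have $\|\cdot\|_m$-norm at most $\epsilon_N$, with $\epsilon_N\to0$.

On such a circle, for large $N$,
$$s=(\varphi e_{\ge N}-\alpha^{-1}e_{<N})(1-\varepsilon)^{-1}=\sum_j s_j\alpha^j$$
is a right inverse of $\psi-\alpha$. This means $\psi s_j-s_{j-1}=\delta_{j0}$. The operator $\nu_N=-s_{-1}$ has four properties.

* Its image is tempered, because $\psi^ks_{-1}=s_{-1-k}$.
* $1-\nu_N$ is positive. Indeed it equals $\psi^{k+1}s_k$ for all $k\ge0$, and for fixed $x$ all $s_kx$ lie in one step. So its image lies in $D^0$.
* $\nu_N$ is negative. Indeed, modulo negative operators, $\alpha s\equiv\sum_{j\ge1}(\alpha\varphi e_{\ge N})^j$, and this has constant term zero.
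* For $x\in D^m$ we have $\|\nu_Nx-e_{<N}x\|_m\le\epsilon_N\|x\|_m$. So $\nu_Nx\to x$ in $D_m$.

By the last property, an element of $D^m$ orthogonal to all tempered elements is zero. Since $m$ is arbitrary, $V_{\rm t}^\perp=0$.

Apply one $\nu_N$ on both summands of $V=D\oplus wgD$. This gives a negative operator $\nu$ with image in $V_{\rm t}$, such that $1-\nu$ is positive. Then $1-\Theta-\nu$ is a kernel operator. By Lemma 4.1, $(\Theta+\nu)u=1-f$ for some operator $u$ and some $f$ of finite rank.

Since $V_{\rm t}^\perp=0$, the space $V_{\rm t}$ surjects onto $V/\ker f$. Choose a projector $f'$ with kernel $\ker f$ and image in $V_{\rm t}$. Then
$$1=a_1+a_2,\qquad a_1=\Theta u(1-f'),\qquad a_2=\nu u(1-f')+f',$$
where $a_1(V)\subset M$ and $a_2(V)\subset V_{\rm t}$. Consequently both $a_1(V_{\rm t})$ and $a_2(M)$ lie in $M\cap V_{\rm t}$.

Let $\ell$ vanish on $M\cap V_{\rm t}$. Then $\ell a_1$ vanishes on $V_{\rm t}$, so $\ell a_1=0$. For $v\in M$ we get $\ell(v)=\ell(a_2v)=0$. ∎

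**Lemma 8.5.** *If $v,v'\in M\cap V_{\rm t}$, then $\langle v,v'\rangle=0$.*

*Proof.* Work over $C^{-1}\le|\alpha|\le C$, where $C$ strictly exceeds the four exponential growth rates attached to $v$ and $v'$.

We first solve
$$(g^{-1}-\alpha)\tilde v=v,\qquad\tilde v\in V_A.\tag{11}$$
Put $I=(g^{-1}-\alpha)V_A$. For $x\in D$,
$$(g^{-1}-\alpha)s_\alpha x=x+g^{-1}\mathrm{Res}_{\mathcal O^\times}s_\alpha x.$$
So $D\subset I+Y_A$. Both $I$ and $Y_A$ are stable under applying $w$ and inverting $\alpha$, so also $wD\subset I+Y_A$. Hence $v\equiv y\pmod I$ for some $y\in Y_A$.

At each $\alpha$, both $v$ and $(g^{-1}-\alpha)V$ are orthogonal to $E_{1/\alpha}$. By Lemmas 8.1 and 6.2, $y(\alpha)\in\mathcal C_\alpha$. Therefore
$$y=(1-\alpha\varphi)\lambda_\alpha y=(g^{-1}-\alpha)g\lambda_\alpha y\in I,$$
which solves (11).

Put $\Xi=\langle\tilde v,v'\rangle\in A$. We show that $\Xi=0$. On the outer circle $|\alpha|=C$, the series
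$$x=-\sum_{k\ge0}\alpha^{-k-1}\psi^k\mathrm{Res}_{\mathcal O}v$$
converges and solves $(\psi-\alpha)x=\mathrm{Res}_{\mathcal O}v$. So $\mathrm{Res}_{\mathcal O}\tilde v-x$ is killed by $\psi-\alpha$. By Lemma 8.1 it is the restriction of an analytic family $z(\alpha)\in E_\alpha$ on that circle.

Write $\tilde v-z=\sum v_j\alpha^j$. Since $v'\in M$, we have $\Xi=\sum\langle v_j,v'\rangle\alpha^j$. For $j\ge0$ we have $\mathrm{Res}_{\mathcal O}v_j=0$, and (11) gives $v_{j+k}=g^kv_j$ for $k\geq0$. Hence
$$\langle v_j,v'\rangle=\langle v_{j+k},g^kv'\rangle=\langle v_{j+k},\,w\psi^k\mathrm{Res}_{\mathcal O}wv'\rangle.$$
In a fixed step, the first argument is $O(C^{-k})$ and the second grows at an exponential rate smaller than $C$. Letting $k\to\infty$ shows that $\Xi$ has no terms of degree $j\ge0$.

Now replace $(\tilde v(\alpha),v,v')$ by $(-\alpha^{-1}gw\tilde v(\alpha^{-1}),\,wv,\,gwv')$. This preserves (11) and replaces $\Xi(\alpha)$ by $\pm\alpha^{-1}\Xi(\alpha^{-1})$. So $\Xi$ has no terms of negative degree either.

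Thus $\langle\tilde v,v'\rangle=0$. The same argument applies to $gv'$. Therefore $\langle v,v'\rangle=\langle\tilde v,(g-\alpha)v'\rangle=0$. ∎

## 9. Proofs of Theorem B and Corollary C

**Stability of $M$.** Lemma 8.5, together with Lemma 8.4 applied in each variable, gives $M\subset M^\perp$. Lemma 8.2 gives $E\subset M$, so $M^\perp\subset E^\perp=M$. Thus $M=M^\perp$.

Taking orthogonals in $u(b)E\subset M$ gives $M\subset u(b)M$ for every $b\in F$. The matrices $u(b)$, the diagonal matrices and $w$ generate $G$. So $M$ is $G$-stable.

**Parts 1–3.** Let $H$ be the subgroup of the norm-one torus from §5. By Lemma 5.1, $V\cong R(H)^{2n_H}$. The subspace $M$ is closed and $H$-stable, hence a $\mathcal D(H)$-submodule.

The polarization $\Theta$ has image in $M$, and the polarization $1-\Theta^*$ is the identity on $M^\perp=M$. By Lemma 4.2, there is a basis in which
$$V=R(H)^{2n_H},\qquad M=\mathcal D(H)^{2n_H}.$$
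Therefore
$$\Pi(D)=(R(H)/\mathcal D(H))^{2n_H}\cong C^{\rm la}(H,K)^{2n_H},$$
which is a space of compact type. The pairing identifies $M$ with $\Pi(D)^*\otimes(\omega\circ\det)$. This identification is topological by the open mapping theorem.

In these coordinates, the quotient map takes the negative part of a Laurent series in $Z$. For large $m$ it extends continuously from $V^m$ to the Banach space $V_m$. The group $\mathrm{GL}_2(\mathcal O)$ acts locally $F$-analytically on $V_m$. Hence all orbit maps of $\Pi(D)$ are locally $F$-analytic.

The dual of $\Pi(D)$ is finitely generated over $\mathcal D(H)$, hence over $\mathcal D(\mathrm{GL}_2(\mathcal O))$. This is strong admissibility. The central character and the Casimir eigenvalue were computed in §3.

**Part 4.** Suppose $\Pi(D)\cong\Pi(D')$. The central characters agree, so duality gives a $G$-isomorphism $M\to M'$. Extend it $R(H)$-linearly to an isomorphism $\iota:V\to V'$. Use the same radii $\rho_m$ for both modules.

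*The map $\iota$ commutes with $\mathfrak g$.* The space $\mathfrak g\otimes_FK$ has a basis of eigenvectors for $\mathrm{Ad}(H)$. Such an eigenvector $X$ satisfies $fX=X\tau_X(f)$ for $f\in R(H)$, where $\tau_X$ is the twist by its eigencharacter. Since $\iota$ commutes with $X$ on $M$, it does so on $V=R(H)M$.

*The map $\iota$ commutes with $G$.* For $h\in G$, the map $h^{-1}\iota h-\iota$ commutes with $\mathfrak g$ and factors through $\Pi(D)$. A generator of $\mathrm{Lie}(H)$ acts by $t(Z)$. It is locally nilpotent on the dense subspace of $\Pi(D)$ spanned by negative powers of $Z$, and it is injective on $V'$. So $h^{-1}\iota h=\iota$.

*The map $\iota$ sends $D$ to $D'$.* By Lemma 5.1, $\iota$ induces a bounded map $V_m\to V'_m$ for large $m$. Consider its component
$$j:D_m\to(D'\boxtimes w\pi\mathcal O)_m,$$
which commutes with $u^+$. Put $s_b=u(b)g^m$. The source is the sum of the $s_bD_0$ for $b\in\mathcal O/\pi^m$. The target is the sum of the $ws_bD'_0$ for $b\in\pi\mathcal O/\pi^m$.

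Give both sums the maximum norm, and put $c=|\pi|^{-m}\|t\|_0$. On the source, $u^+$ acts on each summand by $\pi^{-m}t$. It is invertible, with inverse of norm $c^{-1}$. On the target it acts by
$$\mathrm{Ad}(s_b^{-1})u^-=-b^2\pi^{-m}u^+-b(E_{11}-E_{22})+\pi^mu^-,$$
which has norm at most $|\pi|^2c$ for large $m$. From $j=u^+j(u^+)^{-1}$ we get $\|j\|\le|\pi|^2\|j\|$. So $j=0$.

Restriction to a circle is injective, so $\iota(D)\subset D'$. By symmetry, equality holds. The map $\iota|_D$ is continuous and $P^+$-equivariant. It is therefore $R^+$-linear, hence $R$-linear, and it commutes with $\varphi$ and $\Gamma$. So $D\cong D'$. The converse is clear, since the construction commutes with isomorphisms. ∎

**Proof of Corollary C.** The operator $\psi=q^{-1}\varphi^{-1}\mathrm{Tr}$ is defined over $L$, and so is the pairing up to a scalar. The proof of Proposition 6.1 works over $L$, with eigenvectors taken over finite extensions. It gives right inverses of $\psi-\alpha$ over all closed annuli.

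Extending scalars, $\psi-\alpha$ is surjective on $D(W)_K$ for every $\alpha\in K^\times$. By duality, $\varphi$ has no eigenvector there. So Theorem B applies.

Suppose $W$ and $W'$ give isomorphic representations. By part 4, $D(W)_K\cong D(W')_K$. Apply a suitable continuous $L$-linear form $K\to L$ to the coefficients of an isomorphism. This gives a nonzero map $D(W)\to D(W')$, hence a nonzero map $W\to W'$. Both representations are irreducible, being non-trianguline. So $W\cong W'$. ∎
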